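\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\OO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}
\def\cL{{\mathcal L}}
\def\cD{{\mathcal D}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}
\title[Autoequivalence groups and residual finiteness]{Autoequivalence groups of K3 surfaces and residual finiteness}
\author{Claude}
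\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns finite quotients and linear representations of derived
autoequivalence groups of K3 surfaces. First, for Picard number at least ten
and all but finitely many N\'eron--Severi lattices, we prove that the shift and
the spherical twist by the structure sheaf have order dividing four in every
finite quotient and every linear representation. Hence the autoequivalence
group is neither residually finite nor linear, even modulo shifts. Second, we
show that this failure occurs in every Picard number from $4$ to $20$. Third,
we treat some Kummer surfaces, Hilbert schemes of points and Kuznetsov
components of cubic fourfolds.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and results}
The autoequivalence group $\Aut(D^b(S))$ of a K3 surface $S$ is often compared
with the mapping class group of a Riemann surface. In this comparison,
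spherical twists \cite{ST} correspond to Dehn twists, and Bridgeland's space of
stability conditions \cite{Bri} corresponds to Teichm\"uller space (see
\cite{Smi}). Grossman \cite{Gro} proved that mapping class groups are
residually finite: every non-trivial element survives in a finite quotient.
In particular, a Dehn twist has arbitrarily large order in finite quotients.
The corresponding question for K3 surfaces is the following.

\begin{que}\label{question}
Is $\Aut(D^b(S))$ residually finite? Is it linear? What is the answer for the
quotient $\Aut(D^b(S))/\ZZ[1]$ by the shifts?
\end{que}

For Picard number one, Bayer and Bridgeland \cite{BB} determined the group.
It has a subgroup of finite index which is the product of $\ZZ$ and a finitely
generated free group, and all the answers are affirmative. For higher Picard
number, Bridgeland \cite{Bri} conjectured a description of the group in terms of
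the complement of an infinite hyperplane arrangement. Even granting this
conjecture, the answer is not apparent. To our knowledge,
Question \ref{question} has not been decided in the literature for any K3
surface of Picard number at least two.

We answer it negatively for almost all N\'eron--Severi lattices of large rank.
The obstruction comes from a theorem of Deligne. Let $\widetilde{\Sp}_4(\ZZ)$ be
the inverse image of $\Sp_4(\ZZ)$ in the universal cover of $\Sp_4(\RR)$, and let
$z$ be a generator of its central subgroup $\pi_1(\Sp_4(\RR))\simeq\ZZ$.

\begin{thm}[\cite{Del}]\label{Deligne}
Every subgroup of finite index in $\widetilde{\Sp}_4(\ZZ)$ contains $z^2$.
\end{thm}

We call an element of a group \emph{invisible} if it lies in the kernel of every
finite dimensional linear representation over every field. An invisible element
dies in every finite quotient. So a group with a non-trivial invisible element
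is neither residually finite nor linear. Our first result is as follows.

\begin{thm}\label{main1}
There is a constant $d_0$ with the following property. Let $S$ be a K3 surface
with $\rho(S)\geq 10$ and $|\det \NS(S)|\geq d_0$.
\begin{itemize}
\item[(1)] The shift $[4]$ is invisible in $\Aut(D^b(S))$.
\item[(2)] Every $(-2)$-class of positive rank is the Mukai vector of a
spherical vector bundle $A$ such that $T_A^4$ is invisible. In particular,
$T_{\OO_S}^4$ is invisible.
\item[(3)] The groups $\Aut(D^b(S))$ and $\Aut(D^b(S))/\ZZ[1]$ are neither
residually finite nor linear.
\end{itemize}
Statement $(1)$ also holds when $\rho(S)=9$ and $|\det\NS(S)|\geq d_0$.
\end{thm}

The condition on the determinant excludes only finitely many lattices. The proof
does not assume Bridgeland's conjecture. Our second result has an explicit
hypothesis and reaches smaller Picard numbers.

\begin{thm}\label{main2}
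Let $S$ be a K3 surface with $\rho(S)\geq4$ such that $D^2\in 8\ZZ$ for all
$D\in\NS(S)$. Assume that $(\langle 2\rangle\oplus\NS(S))\otimes\QQ$ contains a
totally isotropic plane, which is automatic if $\rho(S)\geq 6$. Then
$\Aut(D^b(S))$ and $\Aut(D^b(S))/\ZZ[1]$ are neither residually finite nor linear.
\end{thm}

\begin{cor}\label{allranks}
For every $4\leq\rho\leq20$, there is a K3 surface of Picard number $\rho$ for
which all parts of Question \ref{question} have a negative answer.
\end{cor}

Our third result concerns related varieties and categories. In Section 7, we
show that the autoequivalence group is not residually finite for the Fermat
quartic surface, for Hilbert schemes of points on the surfaces in
Theorem \ref{main1}, and for certain Kuznetsov components of cubic fourfolds.

The proofs have two steps. In the first step, we take an orbit of $\Sp_4(\RR)$
in the space of central charges which misses all the hyperplanes orthogonal to
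$(-2)$-classes, and lift it to the space of stability conditions. This gives a
homomorphism from a subgroup of finite index in Deligne's group to
$\Aut(D^b(S))$. It sends $z$ to $[\pm2]$. For an orbit running alongside one of
the hyperplanes, it sends $z$ to the square of a spherical twist, up to shift and
inverse. In the second step, we prove that such orbits exist in every lattice of
sufficiently large rank and determinant (Theorem \ref{existence}).

Several of the ideas have precedents. Toledo \cite{Tol} found central extensions
of Deligne's type in complements of totally geodesic divisors, by means of the
normal circle bundle, and Subsection 4.3 adapts this idea. Deligne's theorem was
applied to mapping class groups of high dimensional manifolds in \cite{KR}, and
to quotients of mapping class groups of surfaces in \cite{Now}. Central
extensions of arithmetic groups by shifts are familiar for abelian varieties
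\cite{Pol}, where there are no hyperplanes to avoid. Huybrechts \cite{Huy} and
Ouchi \cite{Ouc} used the covering property of the space of stability conditions
to study finite groups of autoequivalences; we apply it to an orbit of a Lie
group. Subdomains missing the $(-2)$-hyperplanes were used by Nikulin \cite{Nik2}
as obstructions to reflective modular forms, and Ma \cite{Ma} proved a related
finiteness theorem for such forms.

We do not compute $d_0$. We leave Question \ref{question} open for the lattices
not covered by the results above, and in particular for $\rho(S)=2,3$.

\subsection{Notation}
All varieties are complex and projective. Autoequivalences are exact and
$\CC$-linear, and are taken up to isomorphism. For a lattice $\Lambda$, we write
$\Lambda^*$ for its dual and $\Lambda(m)$ for $\Lambda$ with the form multiplied
by $m$. The hyperbolic plane is denoted by $U$, and the lattice of rank one with
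a generator of square $m$ by $\langle m\rangle$. If $V$ is a non-degenerate
subspace of a quadratic space, $x_V$ is the orthogonal projection of $x$ to $V$.

\section{K3 surfaces and stability conditions}
This section collects the facts about autoequivalences and stability conditions
that we need. Throughout, $S$ is a K3 surface of Picard number $\rho$.

\subsection{Mukai lattices and spherical twists}
The group $H^*(S,\ZZ)$ carries the Mukai pairing
\[((r,c,s),(r',c',s'))=c\cdot c'-rs'-r's .\]
We put
\[N:=H^0(S,\ZZ)\oplus\NS(S)\oplus H^4(S,\ZZ),\qquad
\Delta:=\{\delta\in N\mid \delta^2=-2\}.\]
The lattice $N$ is even of signature $(2,\rho)$, and $|\det N|=|\det\NS(S)|$. Its
orthogonal complement is the transcendental lattice $T_S$. We call $r$ the rank
of $(r,c,s)$. An autoequivalence $\Phi$ induces a Hodge isometry $\Phi^H$ of
$H^*(S,\ZZ)$.

For a spherical object $A$, the twist $T_A(E)$ is the cone of the evaluation map
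$\mathbf{R}\mathrm{Hom}(A,E)\otimes A\to E$. It satisfies $T_A(A)\simeq A[-1]$
\cite{ST}.

\begin{lem}\label{notshift}
For $k\geq1$, the autoequivalence $T_{\OO_S}^k$ is not a shift.
\end{lem}
\begin{proof}
Write $T=T_{\OO_S}$ and take a point $x\in S$. We have $T(\OO_x)\simeq I_x[1]$.
The complex
$\mathbf{R}\mathrm{Hom}(\OO_S,T^k\OO_x)\simeq\mathbf{R}\mathrm{Hom}(\OO_S[k],\OO_x)$
is $\CC[-k]$, so $T^{k+1}\OO_x$ is the cone of a map $\OO_S[-k]\to T^k\OO_x$. By
induction, $T^k\OO_x$ lies in degrees $[-1,k-2]$, and its cohomology sheaf in
degree $-1$ is $I_x$. Thus it is not a shift of $\OO_x$.
\end{proof}

\subsection{Spaces of stability conditions}
Consider the vectors $\Omega\in N\otimes\CC$ whose real and imaginary parts span
a positive definite plane. They form an open set with two components. Let $\cP^+$
be the component containing $e^{i\omega}$ for an ample class $\omega$, and put
\[\cP^+_0:=\cP^+\setminus\bigcup_{\delta\in\Delta}\delta^\perp .\]

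\begin{lem}[cf. Lemma 8.2 in \cite{Bri}]\label{finite}
For a compact set $K\subset\cP^+$ and $c>0$, only finitely many $\delta\in\Delta$
satisfy $|(\Omega,\delta)|\leq c$ for some $\Omega\in K$.
\end{lem}
\begin{proof}
Let $P$ be the plane spanned by $\mathrm{Re}\,\Omega$ and $\mathrm{Im}\,\Omega$.
The form $x\mapsto 2x_P^2-x^2$ on $N\otimes\RR$ is positive definite and depends
continuously on $\Omega$. It is uniformly bounded on the classes in question.
\end{proof}

Let $\Stab^\dagger(S)$ be the distinguished component of the space of stability
conditions. The central charge of $\sigma\in\Stab^\dagger(S)$ is
$(\pi(\sigma),v(-))$ for a unique $\pi(\sigma)\in N\otimes\CC$, where $v$ is the
Mukai vector. Let $\Aut^\dagger\subset\Aut(D^b(S))$ be the subgroup preserving
$\Stab^\dagger(S)$, and let $\Aut^\dagger_0\subset\Aut^\dagger$ be the subgroup
acting trivially on $H^*(S,\ZZ)$. We have $\pi(\Phi\sigma)=\Phi^H\pi(\sigma)$.

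\begin{thm}[Theorem 1.1 and Section 13 in \cite{Bri}]\label{covering}
The map $\pi:\Stab^\dagger(S)\to\cP^+_0$ is a Galois covering with group
$\Aut^\dagger_0$.
\end{thm}

\begin{thm}[Proposition 7.9 in \cite{Har}]\label{lifts}
Every isometry of $H^*(S,\ZZ)$ which is the identity on $T_S$ and preserves
$\cP^+$ is induced by an element of $\Aut^\dagger$.
\end{thm}

By Theorem \ref{covering}, a loop in $\cP^+_0$ has a \emph{monodromy} in
$\Aut^\dagger_0$. Up to conjugation, it depends only on the free homotopy class
of the loop. The loop $e^{i\theta}\Omega$, $0\leq\theta\leq2\pi$, changes all
phases by $2$, so its monodromy is $[\pm2]$.

\subsection{Loops around hyperplanes}
Here we identify the monodromy around a hyperplane $\delta^\perp$. Consider the
vectors $e^{\beta+i\omega}$ with $\beta,\omega\in\NS(S)\otimes\RR$ and $\omega$
ample. For $\delta\in\Delta$ of positive rank, the \emph{slit} of $\delta$ is the
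set of such vectors with $(e^{\beta+i\omega},\delta)\in\RR_{\leq0}$. Let $\cL$ be
the set of such vectors lying on no slit. Let $\cU\subset\Stab^\dagger(S)$ be the
open set where all the sheaves $\OO_x$ are stable of the same phase.

\begin{thm}[Propositions 10.3, 11.2, Theorem 12.1 and the proof of
Proposition 13.2 in \cite{Bri}]\label{chamber}
\leavevmode
\begin{itemize}
\item[(1)] The map $\pi$ has a continuous section $\cL\to\cU$, whose image meets
every $\widetilde{\mathrm{GL}}{}^+_2(\RR)$-orbit in $\cU$ exactly once. In
particular, two points of $\cU$ with the same central charge differ by an even
shift.
\item[(2)] The boundary of $\cU$ is a locally finite union of walls of real
codimension one. At a general point of it, with central charge $Z$, one of the
following holds.
\begin{itemize}
\item[(a)] There is a smooth rational curve $C$ with $Z(\OO_C)/Z(\OO_x)\in\RR$.
\item[(b)] There is a spherical vector bundle $A$ with
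$Z(A)/Z(\OO_x)\in\RR_{>0}$, and the other side of the wall lies in $T_A^{2}\cU$
or in $T_A^{-2}\cU$.
\end{itemize}
\end{itemize}
\end{thm}

A \emph{meridian} of $\delta^\perp$ is the boundary, with either orientation, of
a holomorphic disc in $\cP^+$ which meets $\delta^\perp$ transversally in one
point and meets no other hyperplane of the arrangement. The set
$\delta^\perp\cap\cP^+$ is connected, and it stays connected when the other
hyperplanes are removed. So any two meridians of $\delta^\perp$ are freely
homotopic up to orientation.

\begin{prop}\label{meridian}
Let $\delta\in\Delta$ have positive rank. There are a spherical vector bundle $A$
with $v(A)=\delta$ and an integer $j$ such that the monodromy of any meridian of
$\delta^\perp$ is conjugate to $(T_A^{2}[2j])^{\pm1}$. If $\delta=(1,0,1)$, then
$A=\OO_S$.
\end{prop}
\begin{proof}
For $\delta'=(r',c',s')\in\Delta$ with $r'>0$, we have
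\begin{equation}\label{charge}
(e^{\beta+i\omega},\delta')
=\frac{r'^2\omega^2-(c'-r'\beta)^2-2}{2r'}+i\,\omega\cdot(c'-r'\beta).
\end{equation}
On the slit of $\delta'$, the Hodge index theorem gives $(c'-r'\beta)^2\leq0$, so
\eqref{charge} lies in $[-1,0]$. By Lemma \ref{finite}, the slits are locally
finite.

Write $\delta=(r,c,s)$ and put $\beta=c/r$. Choose a real ample class $\omega$
with $\omega^2=2/r^2$ which is orthogonal to no non-zero element of $\NS(S)$.
Then $e^{\beta+i\omega}\in\delta^\perp$. Suppose that this point lies on the slit
of $\delta'$. Then $c'/r'=c/r$. The equation $r's'-c'^2/2=1$ shows that $(r',c')$
is primitive, and likewise $(r,c)$ is primitive. Hence $\delta'=\delta$. The
point also lies on no hyperplane of a class of rank zero, by the choice of
$\omega$. So near this point, $\cL$ is the complement of the slit of $\delta$.

For $\tau\in\CC$ near $1$, we have $(e^{\beta+i\tau\omega},\delta)=(\tau^2-1)/r$.
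A small circle around $\tau=1$ therefore gives a meridian which crosses the slit
of $\delta$ once and otherwise lies in $\cL$. We lift it, starting from the
section in Theorem \ref{chamber} (1). After a small perturbation, the lift leaves
$\cU$ through a general point of the boundary. Case (a) cannot occur over the
ample cone. In case (b), the crossing point lies on the slit of $v(A)$, because
$Z(\OO_x)=-1$. So $v(A)=\delta$, and the rest of the lift lies in
$T_A^{\pm2}\cU$. By Theorem \ref{chamber} (1), the monodromy is $T_A^{\pm2}$
composed with an even shift. Finally, a vector bundle with Mukai vector $(1,0,1)$
is trivial.
\end{proof}

\section{Deligne's group and split subspaces}
This section explains how $\Sp_4$ acts on a quadratic space of signature $(2,n)$.
We write $G:=\Sp_4(\RR)$ and denote its universal cover by $\widetilde G$.

\subsection{Invisible elements}
The invisible elements of a group form a normal subgroup, and homomorphisms send
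invisible elements to invisible elements.

\begin{lem}\label{invisible}
Let $\Gamma\subset\Sp_4(\ZZ)$ be a subgroup of finite index, and let
$\widetilde\Gamma$ be its inverse image in $\widetilde G$. Then $z^2$ is
invisible in $\widetilde\Gamma$.
\end{lem}
\begin{proof}
The group $\widetilde\Gamma$ is finitely generated. By Malcev's theorem, its
image under any linear representation is residually finite. By
Theorem \ref{Deligne}, the element $z^2$ dies in every finite quotient of
$\widetilde\Gamma$. So it dies in the image.
\end{proof}

\subsection{Split subspaces}
Let $\Lambda$ be a lattice of signature $(2,n)$.

\begin{dfn}
A subspace $V\subset\Lambda\otimes\QQ$ is \emph{split} if it is isometric to
$(U\oplus U\oplus\langle-a\rangle)\otimes\QQ$ for some $a>0$. A subspace $V$ of
signature $(2,k)$ \emph{avoids} a vector $x$ if $x_V\neq0$ and $x_V^2\geq0$.
\end{dfn}

\begin{lem}\label{avoid}
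Let $V\subset\Lambda\otimes\QQ$ be a subspace of signature $(2,k)$.
\begin{itemize}
\item[(1)] $V$ avoids every non-zero $x$ with $x^2\geq0$.
\item[(2)] If $V$ avoids $x$, then so does every subspace of $V$ of signature
$(2,k')$.
\item[(3)] If $V$ avoids $x$, then no positive definite plane in $V\otimes\RR$ is
orthogonal to $x$.
\end{itemize}
\end{lem}
\begin{proof}
Statement (1) holds because $V^\perp$ is negative definite. Statement (2) follows
by applying (1) to $x_V$ inside $V$. For (3), note that the orthogonal complement
of a positive definite plane in $V\otimes\RR$ is negative definite, so it cannot
contain $x_V$.
\end{proof}

The class $z$ is represented by the loop
$\ell(\theta)=\mathrm{diag}(e^{i\theta},1)$ in the maximal compact subgroup
$\mathrm{U}(2)\subset G$.

\begin{lem}\label{action}
Let $V\subset N\otimes\QQ$ be split. There is a rational isometric action of
$\Sp_4$ on $N\otimes\QQ$, preserving $V$ and trivial on $V^\perp$, with the
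following properties.
\begin{itemize}
\item[(1)] There is $\Omega_1\in\cP^+\cap(V\otimes\CC)$ with orthonormal real and
imaginary parts such that $\ell(\theta)\Omega_1=e^{\pm i\theta}\Omega_1$.
\item[(2)] A subgroup $\Gamma\subset\Sp_4(\ZZ)$ of finite index preserves $N$.
Each $\gamma\in\Gamma$ extends to an isometry $\hat\gamma$ of $H^*(S,\ZZ)$ which
is the identity on $T_S$ and preserves $\cP^+$.
\end{itemize}
\end{lem}
\begin{proof}
The group $\Sp_4$ acts on the primitive part of $\bigwedge^2\QQ^4$, preserving the
wedge pairing. This quadratic space has dimension five and Witt index two. Any
two such spaces are similar, so we obtain an action on $V$.

As a representation of $\mathrm{U}(2)$, the space $V\otimes\RR$ is the orthogonal
sum of the plane on which $\mathrm{U}(2)$ acts by the determinant and the adjoint
representation $\mathfrak{su}(2)$. Both summands are irreducible, hence definite.
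Since $V$ has signature $(2,3)$, the plane is positive definite. A suitably
oriented orthonormal basis of it gives $\Omega_1$.

Since the action is rational, a congruence subgroup $\Gamma$ preserves $N$ and
acts trivially on $N^*/N$. Its elements extend by the identity on $T_S$. They
preserve $\cP^+$ because $G$ is connected.
\end{proof}

\section{Split subspaces and autoequivalences}
We now map Deligne's group to $\Aut(D^b(S))$. Fix a split subspace
$V\subset N\otimes\QQ$, and take $\Gamma$ and $\Omega_1$ as in
Lemma \ref{action}.

\subsection{Lifting equivariant maps}

\begin{prop}\label{lifting}
Let $f:G\to\cP^+_0$ be a continuous map with $f(\gamma g)=\gamma f(g)$ for all
$\gamma\in\Gamma$ and $g\in G$. Then there is a homomorphism
$\Psi:\widetilde\Gamma\to\Aut^\dagger$ such that $\Psi(z)$ is the monodromy of the
loop $f\circ\ell$. In particular, the square of this monodromy is invisible in
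$\Aut(D^b(S))$.
\end{prop}
\begin{proof}
As $\widetilde G$ is simply connected, $f$ lifts to a continuous map
$\tilde f:\widetilde G\to\Stab^\dagger(S)$. Let $\tilde\gamma\in\widetilde\Gamma$
lie over $\gamma\in\Gamma$. By Theorem \ref{lifts}, there is
$\Phi\in\Aut^\dagger$ with $\Phi^H=\hat\gamma$. The points $\Phi\tilde f(1)$ and
$\tilde f(\tilde\gamma)$ both lie over $\gamma f(1)$. By Theorem \ref{covering},
there is a unique $\Psi(\tilde\gamma)\in\Aut^\dagger$ with
\[\Psi(\tilde\gamma)^H=\hat\gamma,\qquad
\Psi(\tilde\gamma)\tilde f(1)=\tilde f(\tilde\gamma).\]
The maps $g\mapsto\Psi(\tilde\gamma)\tilde f(g)$ and
$g\mapsto\tilde f(\tilde\gamma g)$ lift the same map $\widetilde G\to\cP^+_0$ and
agree at $g=1$. Hence they are equal. It follows that
\[\Psi(\tilde\gamma_1)\Psi(\tilde\gamma_2)\tilde f(1)
=\Psi(\tilde\gamma_1)\tilde f(\tilde\gamma_2)
=\tilde f(\tilde\gamma_1\tilde\gamma_2).\]
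By uniqueness, $\Psi$ is a homomorphism. The lift of $f\circ\ell$ starting at
$\tilde f(1)$ ends at $\tilde f(z)=\Psi(z)\tilde f(1)$. The last assertion follows
from Lemma \ref{invisible}.
\end{proof}

\subsection{Shifts}

\begin{prop}\label{shift}
If $V$ avoids every element of $\Delta$, then $[4]$ is invisible in
$\Aut(D^b(S))$.
\end{prop}
\begin{proof}
Put $f(g):=g\Omega_1$. By Lemma \ref{avoid} (3), the map $f$ takes values in
$\cP^+_0$. The loop $f\circ\ell$ is $e^{\pm i\theta}\Omega_1$, and its monodromy
is $[\pm2]$. Now apply Proposition \ref{lifting}.
\end{proof}

\subsection{Spherical twists}
Next we start from an orbit inside a hyperplane and push it off in the normal
direction.

\begin{prop}\label{twist}
Let $\delta\in\Delta$ have positive rank, and let $A$ be as in
Proposition \ref{meridian}. Assume that $V\subset\delta^\perp$ and that $V$ avoids
every element of $\Delta\setminus\{\pm\delta\}$. Then $T_A^4[4j]$ is invisible in
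$\Aut(D^b(S))$ for some $j\in\ZZ$.
\end{prop}
\begin{proof}
For $\Omega\in G\cdot\Omega_1$, we put
\[\varepsilon(\Omega):=\frac13\min\Bigl(\{1\}\cup
\{\,|(\Omega,\delta')|\mid\delta'\in\Delta\setminus\{\pm\delta\}\}\Bigr).\]
By Lemma \ref{finite} and Lemma \ref{avoid} (3), this function is continuous and
positive. It is invariant under $\Gamma$, because $\Gamma$ preserves $\Delta$ and
fixes $\delta$.

We claim that the disc $\{\Omega+u\delta\mid u\in\CC,\ |u|\leq\varepsilon(\Omega)\}$
lies in $\cP^+$ and misses $\delta'^\perp$ for all
$\delta'\in\Delta\setminus\{\pm\delta\}$. The real and imaginary parts of $\Omega$
are orthonormal and orthogonal to $\delta$. So the Gram matrix of the real and
imaginary parts of $\Omega+u\delta$ has eigenvalues $1$ and $1-2|u|^2>0$. This
proves the first part.

For the second part, put $t:=(\delta,\delta')$. It is enough to show that
\begin{equation}\label{estimate}
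|(\Omega,\delta')|>\varepsilon(\Omega)\,|t|.
\end{equation}
If $|t|\leq2$, this follows from the definition of $\varepsilon$. Let $|t|\geq3$.
The projection $\xi$ of $\delta'$ to $\delta^\perp$ satisfies $\xi^2=t^2/2-2$. Let
$P$ be the positive definite plane defined by $\Omega$. Since $P^\perp$ is
negative definite, we obtain
\[|(\Omega,\delta')|^2=\xi_P^2\geq\xi^2=\frac{t^2}{2}-2>\frac{t^2}{9}.\]
As $\varepsilon\leq1/3$, this proves \eqref{estimate} and the claim.

Since $(\Omega+u\delta,\delta)=-2u$, the formula
\[f(g):=g\Omega_1+\varepsilon(g\Omega_1)\,\delta\]
defines a continuous $\Gamma$-equivariant map $G\to\cP^+_0$. Put
$\varepsilon_1:=\varepsilon(\Omega_1)$. The function $\varepsilon$ does not change
when $\Omega$ is multiplied by $e^{i\theta}$, so
\[f(\ell(\theta))=e^{\pm i\theta}\Omega_1+\varepsilon_1\delta
=e^{\pm i\theta}\bigl(\Omega_1+\varepsilon_1e^{\mp i\theta}\delta\bigr).\]
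This loop lies on the torus
$\{e^{i\theta_1}(\Omega_1+\varepsilon_1e^{i\theta_2}\delta)\}\subset\cP^+_0$. On
this torus it is homotopic to the product of a scalar loop and the loop
$\Omega_1+\varepsilon_1e^{\mp i\theta}\delta$. By the claim, the latter is a
meridian of $\delta^\perp$. By Proposition \ref{meridian}, the monodromy of
$f\circ\ell$ is conjugate to $(T_A^2[2j])^{\pm1}$ for some $j$. We conclude by
Proposition \ref{lifting}.
\end{proof}

\section{Split subspaces of lattices with large determinant}
This section is purely about lattices. Its aim is the following theorem.

\begin{thm}\label{existence}
Let $n\geq9$ and $C>0$. There is a constant $d(n,C)$ with the following property.
For every even lattice $\Lambda$ of signature $(2,n)$ with
$|\det\Lambda|\geq d(n,C)$, there is a split subspace of $\Lambda\otimes\QQ$ which
avoids every non-zero $x\in\Lambda$ with $x^2\geq-C$.
\end{thm}

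We first enlarge $\Lambda$ to a lattice $U\oplus U\oplus W(-1)$. We then arrange
that $W$ has no short vectors, and finally we write down the subspace.

\subsection{Overlattices}
We use two results of Nikulin \cite[Corollaries 1.13.3 and 1.13.5]{Nik}. Let $L$
be an even indefinite lattice such that $L^*/L$ is generated by $l$ elements. If
$\mathrm{rk}\,L\geq l+2$, then $L$ is unique in its genus. If
$\mathrm{rk}\,L\geq l+3$, then $U$ is an orthogonal summand of $L$.

\begin{lem}\label{over}
An even lattice $\Lambda$ of signature $(2,n)$ with $n\geq9$ has finite index in a
lattice $U\oplus U\oplus W(-1)$, where $W$ is even and positive definite of rank
$n-2$ and
\[\det W\geq|\det\Lambda|^{1/(n+2)}.\]
Moreover, $W$ may be replaced by any lattice in its genus.
\end{lem}
\begin{proof}
For each prime $q$, the lattice $\Lambda\otimes\ZZ_q$ is an orthogonal sum of
rescaled unimodular lattices of rank at most two. Let $B_q$ be a summand of the
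largest scale, and let $A_q$ be the sum of the others. The exponent of
$B_q^*/B_q$ equals the exponent of the $q$-part of $\Lambda^*/\Lambda$.

Choose a maximal even lattice $A'_q\supset A_q$ in $A_q\otimes\QQ_q$. This space
has dimension at least $9$, and anisotropic spaces over $\QQ_q$ have dimension at
most $4$. So its Witt index is at least $3$. A maximal lattice splits off as many
hyperbolic planes as the ambient space \cite[\S82H]{OM}, so $U^{\oplus3}$ is a
summand of $A'_q$. If $q\nmid\det\Lambda$, then $A'_q=A_q$. Hence there is an even
lattice $\Lambda'\supset\Lambda$ with $\Lambda'\otimes\ZZ_q=A'_q\oplus B_q$ for all
$q$.

The group $\Lambda'^*/\Lambda'$ is generated by $n-4$ elements. Applying Nikulin's
splitting result twice, we get $\Lambda'\simeq U\oplus U\oplus W(-1)$. The order
$\det W$ of $\Lambda'^*/\Lambda'$ is at least the exponent of $\Lambda^*/\Lambda$,
which is at least $|\det\Lambda|^{1/(n+2)}$. The last assertion holds because
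$\Lambda'$ is unique in its genus.
\end{proof}

\subsection{Definite lattices without short vectors}

\begin{lem}\label{Siegel}
Fix $r\geq7$ and $M>0$. Let $W$ be a positive definite integral lattice of rank
$r$. If $\det W$ is sufficiently large in terms of $r$ and $M$, then the genus of
$W$ contains a lattice with no non-zero vector of square at most $M$.
\end{lem}
\begin{proof}
Let $t$ be a positive integer. By Siegel's formula \cite{Sie}, the weighted
average over the genus of the number of vectors of square $t$ equals
\[\frac{\pi^{r/2}}{\Gamma(r/2)}\,\frac{t^{r/2-1}}{\sqrt{\det W}}\prod_q\alpha_q ,
\qquad
\alpha_q=\lim_{k\to\infty}
\frac{\#\{w\in W/q^kW\mid w^2\equiv t\bmod q^k\}}{q^{k(r-1)}} .\]
Let $e$ be the $q$-adic valuation of $2t$. At a solution $w$, the gradient
$2(w,-)$ has valuation at most $e$, since its value on $w$ is $2w^2$. By Hensel's
lemma, the quotient defining $\alpha_q$ is constant for $k\geq2e+1$. We obtain
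three bounds.
\begin{itemize}
\item If $q\mid 2t$, the trivial estimate gives $\alpha_q\leq q^{2e+1}$.
\item If $q\nmid2t$, we may take $k=1$. A non-zero polynomial of degree at most
two has at most $2q^{r-1}$ zeros in $\mathbb{F}_q^r$, so $\alpha_q\leq2$.
\item If $q\nmid 2t\det W$, the point count of a smooth affine quadric gives
$\alpha_q\leq1+q^{-(r-1)/2}\leq1+q^{-3}$.
\end{itemize}
Thus the average is at most $c(r,t)\,2^{\nu}/\sqrt{\det W}$, where $\nu$ is the
number of prime factors of $\det W$. This bound tends to zero as
$\det W\to\infty$. For large $\det W$, the sum of the averages over
$1\leq t\leq M$ is less than one, and the lemma follows.
\end{proof}

\subsection{Construction of the subspace}

\begin{proof}[Proof of Theorem \ref{existence}]
Put $r:=n-2\geq7$ and fix an odd prime $p>C$. By Hermite's inequality, there is a
constant $c_r$ such that every positive definite lattice $W$ of rank $r$ has a
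basis $b_1,\dots,b_r$ with $\prod_i|b_i|\leq c_r\sqrt{\det W}$. Here $|\cdot|$ is
the Euclidean length. By Hadamard's inequality, the dual basis
$\eta_1,\dots,\eta_r$ satisfies $|\eta_i|\leq c_r/|b_i|$. We put
$M:=4p^4c_r^2C$.

Let $|\det\Lambda|$ be large. By Lemmas \ref{over} and \ref{Siegel}, we may
enlarge $\Lambda$ and assume that
\[\Lambda=\langle e_1,f_1\rangle\oplus\langle e_2,f_2\rangle\oplus W(-1),\]
where $e_i,f_i$ is the standard basis of $U$, and $|w|^2>M$ for all non-zero
$w\in W$. Then $|\eta_i|<c_r/\sqrt M$.

Every quadratic form over $\mathbb{F}_p$ in at least three variables has a
non-trivial zero. Since $r\geq7$, applying this three times gives a totally
isotropic subspace of dimension three in $W/pW$. Let $w_0,w_1,w_2\in W$ lift a
basis of it, with $w_0=\sum_i k_ib_i$ and $0\leq k_i<p$. We define
\[V:=\langle e_1,\ e_2,\ w_0,\ pf_1+w_1,\ pf_2+w_2\rangle_\QQ .\]
The plane $E:=\langle e_1,e_2\rangle_\QQ$ is totally isotropic. It pairs perfectly
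with the last two generators, and $V\cap E^\perp=E\oplus\QQ w_0$. Hence $V$ is
split. By Lemma \ref{avoid} (1), it remains to show that $V$ avoids every
$x\in\Lambda$ with $-C\leq x^2<0$.

First, we show that $x\notin V$. The five generators of $V$ are linearly
independent in $\Lambda/p\Lambda$, so they generate
$(V\cap\Lambda)\otimes\ZZ_{(p)}$. All their pairings are divisible by $p$. Thus
every element of $V\cap\Lambda$ has square divisible by $p$. Since $p>C$, we have
$x\notin V$.

Next, we estimate $x_{V^\perp}$. Let $\pr$ be the orthogonal projection of
$W\otimes\RR$ to $w_0^\perp$. The vectors $k_j\eta_i-k_i\eta_j\in W^*$ span
$w_0^\perp$ and have length less than $2pc_r/\sqrt M$. If $w\in W$ and
$\pr(w)\neq0$, one of these vectors has non-zero integral pairing with $\pr(w)$.
Therefore
\begin{equation}\label{long}
|\pr(w)|>\frac{\sqrt M}{2pc_r}=p\sqrt C .
\end{equation}
Write $x=\sum_i(l_ie_i+m_if_i)+w$ with $w\in W$, and put
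\[u:=\pr\Bigl(w-\frac{m_1w_1+m_2w_2}{p}\Bigr).\]
Then $x\equiv u$ modulo $V$, so $u\neq0$. As $pu\in\pr(W)$, inequality
\eqref{long} gives $|u|^2>C$. The vector $u$ is orthogonal to $E$ and $w_0$, so
there is $e\in E$ with $u+e\in V^\perp$. Hence $x_{V^\perp}=u+e$ and
$x_{V^\perp}^2=-|u|^2$. We conclude that
\[x_V^2=x^2+|u|^2>0 .\qedhere\]
\end{proof}

\begin{rem}
The condition on the determinant cannot be removed from Theorem \ref{existence}.
For $\Lambda=U^{\oplus2}\oplus E_8(-1)^{\oplus2}$, there is a modular form of
positive weight vanishing exactly on the $(-2)$-hyperplanes \cite{BKPS}. If a
split subspace avoided all $(-2)$-classes, this form would restrict to a nowhere
vanishing Siegel modular form of degree two and positive weight. This contradicts
the Koecher principle.
\end{rem}

\section{Autoequivalence groups of K3 surfaces}
We combine Sections 4 and 5 to prove the results stated in the introduction.

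\begin{proof}[Proof of Theorem \ref{main1}]
Let $d_0$ be the maximum of the numbers $d(n,8)$ for $9\leq n\leq20$.

(1) For $\rho\geq9$, Theorem \ref{existence} applied to $N$ gives a split subspace
avoiding all of $\Delta$. So $[4]$ is invisible by Proposition \ref{shift}.

(2) Let $\rho\geq10$, and let $\delta\in\Delta$ have positive rank. Let $N_\delta$
be the image of $N$ under the orthogonal projection
\[x\mapsto\bar x:=x+\tfrac12(x,\delta)\delta\]
to $\delta^\perp\subset N\otimes\QQ$. We have
$4(\bar x,\bar y)=4(x,y)+2(x,\delta)(y,\delta)$. So $N_\delta(4)$ is an even
lattice of signature $(2,\rho-1)$. Since $\delta$ is primitive,
\[|\det N_\delta(4)|=\tfrac12\cdot4^{\rho+1}\,|\det N|\geq d_0 .\]
For $\delta'\in\Delta\setminus\{\pm\delta\}$, the vector $\bar\delta'$ is non-zero
and has square at least $-8$ in $N_\delta(4)$. By Theorem \ref{existence}, there is
a split subspace $V\subset\delta^\perp$ avoiding all these vectors. Since
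$\delta'_V=\bar\delta'_V$, it avoids $\Delta\setminus\{\pm\delta\}$. By
Proposition \ref{twist}, some $T_A^4[4j]$ is invisible. By (1), so is $T_A^4$. For
$\delta=(1,0,1)$, we have $A=\OO_S$.

(3) By (2) and Lemma \ref{notshift}, the element $T_{\OO_S}^4$ is invisible and
non-trivial in both groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $\delta:=(1,0,1)$. Its orthogonal complement in $N$ is
$\ZZ(1,0,-1)\oplus\NS(S)\simeq\langle2\rangle\oplus\NS(S)$, of signature
$(2,\rho-1)$. It has rank at least five and contains a totally isotropic plane, so
its rational span contains a split subspace $V$. If $\rho\geq6$, the isotropic
plane exists by Meyer's theorem, applied twice.

Let $\delta'=(r,D,s)\in\Delta\setminus\{\pm\delta\}$. Then $rs=1+D^2/2\equiv1$
modulo $4$. Hence $r\equiv s\equiv\pm1$ and $(\delta,\delta')=-(r+s)\equiv2$
modulo $4$. The projection of $\delta'$ to $\delta^\perp$ is therefore a non-zero
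vector of square $(\delta,\delta')^2/2-2\geq0$. By Lemma \ref{avoid} (1), the
subspace $V$ avoids $\delta'$. By Proposition \ref{twist}, some $T_{\OO_S}^4[4j]$
is invisible. By Lemma \ref{notshift}, it is non-trivial even modulo shifts.
\end{proof}

\begin{proof}[Proof of Corollary \ref{allranks}]
By surjectivity of the period map, every primitive sublattice of signature
$(1,\rho-1)$ in $U^{\oplus3}\oplus E_8(-1)^{\oplus2}$ is the N\'eron--Severi
lattice of a K3 surface. For $\rho\leq10$, every even lattice of this signature
occurs \cite[Corollary 2.9]{Mor}.

For $4\leq\rho\leq9$, the lattice $U(4)\oplus\langle-8\rangle^{\oplus(\rho-2)}$
satisfies the hypotheses of Theorem \ref{main2}, because
$\langle2\rangle\oplus\langle-8\rangle$ is isotropic. For $10\leq\rho\leq20$, take
a primitive sublattice $K\subset U^{\oplus2}\oplus E_8(-1)^{\oplus2}$ of signature
$(1,\rho-2)$, and embed $\langle-2m\rangle$ primitively in the third copy of $U$.
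For large $m$, Theorem \ref{main1} applies to $K\oplus\langle-2m\rangle$.
\end{proof}

\section{Kummer surfaces, Hilbert schemes and cubic fourfolds}
We end with further examples. The first has no condition on the determinant. The
subspace used in its proof is the orbifold locus of Nahm and Wendland \cite{NW}.

\begin{prop}\label{Kummer}
Let $Y$ be an abelian surface isogenous to the square of an elliptic curve, and
let $S$ be its Kummer surface. Then $[4]$ is invisible in $\Aut(D^b(S))$.
\end{prop}
\begin{proof}
Let $E_i$, $i\in Y[2]$, be the exceptional curves, and let $\Pi\subset\NS(S)$ be
the saturation of their span. We use three standard facts
\cite[Chapter 14]{HuyK3}. The lattice $\Pi$ contains $\frac12\sum_{i\in H}E_i$ for
every affine hyperplane $H\subset Y[2]$. Its only $(-2)$-classes are the $\pm E_i$.
Its orthogonal complement $K$ in $\NS(S)$ is isometric to $\NS(Y)(2)$.

Put $B:=\frac14\sum_iE_i$, so that $2B\in\Pi$ and $B^2=-2$. We define
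\[V_0:=e^B\cdot\bigl(H^0(S,\QQ)\oplus(K\otimes\QQ)\oplus H^4(S,\QQ)\bigr).\]
Then $V_0^\perp=e^B\cdot(\Pi\otimes\QQ)$. Let $x=(r,c,s)\in\Delta$, and let $y$ be
the component of $c-rB$ in $\Pi\otimes\QQ$. We have $x_{V_0^\perp}=e^By$. We show
that $V_0$ avoids $x$.

Suppose that $y=0$. The component of $c$ in $\Pi\otimes\QQ$ has coefficients in
$\frac12\ZZ$, so $r$ is even, and then $c-rB\in K$. It follows that
$x^2=-2r^2+(c-rB)^2-2rs$ is divisible by $4$, a contradiction. So $y\neq0$.

If $r$ is odd, all sixteen coefficients of $y$ lie in $\frac14+\frac12\ZZ$, and
$y^2\leq-2$. If $r$ is even, then $y=\frac12\sum a_iE_i$ lies in $\Pi^*$. The set
of $i$ with $a_i$ odd meets every affine hyperplane in an even number of points,
so it is empty or has at least four elements. Again $y^2\leq-2$. In both cases
$x_{V_0}^2=-2-y^2\geq0$. If $x_{V_0}=0$, then $x=(0,y,B\cdot y)$ with $y=\pm E_i$,
which is impossible because $B\cdot E_i=-\frac12$.

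The lattice $\NS(Y)$ is isotropic of rank at least three, so $V_0$ contains a
split subspace. We conclude by Lemma \ref{avoid} (2) and Proposition \ref{shift}.
\end{proof}

\begin{eg}
The Fermat quartic $x_0^4+x_1^4+x_2^4+x_3^4=0$ is the Kummer surface of an abelian
surface isogenous to $(\CC/\ZZ[i])^2$ (see \cite[Chapter 14]{HuyK3}). By
Proposition \ref{Kummer}, its autoequivalence group is neither residually finite
nor linear.
\end{eg}

\begin{eg}
Let $S$ be as in Theorem \ref{main1} or Proposition \ref{Kummer}, and let
$n\geq2$. Ploog \cite{Plo} constructed a homomorphism
$\Aut(D^b(S))\to\Aut(D^b(S^{[n]}))$, induced by $\Phi\mapsto\Phi^{\boxtimes n}$. It
sends $[4]$ to $[4n]$, so $[4n]$ is invisible. Thus in every even dimension there
are projective hyperk\"ahler manifolds whose autoequivalence groups are neither
residually finite nor linear.
\end{eg}

\begin{eg}
Let $X$ be a smooth cubic fourfold whose symplectic automorphism group has order
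greater than two, and let $\cD_X$ be its Kuznetsov component. By
\cite[Theorem 1.5 and Section 8]{Ouc}, we have $\cD_X\simeq D^b(S)$ for a K3
surface $S$ with $\rho(S)\geq12$, and the transcendental lattices of $X$ and $S$
agree up to sign. Hence $|\det\NS(S)|=|\det H^{2,2}(X,\ZZ)|$. If this number is at
least $d_0$, then Theorem \ref{main1} shows that $\Aut(\cD_X)$ and
$\Aut(\cD_X)/\ZZ[1]$ are neither residually finite nor linear.
\end{eg}

\begin{thebibliography}{BKPS}
\bibitem[BB]{BB} A. Bayer and T. Bridgeland, \emph{Derived automorphism groups of
K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017), 75--124.

\bibitem[BKPS]{BKPS} R. Borcherds, L. Katzarkov, T. Pantev and
N. Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. 7 (1998),
183--193.

\bibitem[Bri]{Bri} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke
Math. J. 141 (2008), 241--291.

\bibitem[Del]{Del} P. Deligne, \emph{Extensions centrales non r\'esiduellement
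finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris S\'er. A-B 287 (1978),
A203--A208.

\bibitem[Gro]{Gro} E. Grossman, \emph{On the residual finiteness of certain
mapping class groups}, J. London Math. Soc. (2) 9 (1974), 160--164.

\bibitem[Har]{Har} H. Hartmann, \emph{Cusps of the K\"ahler moduli space and
stability conditions on K3 surfaces}, Math. Ann. 354 (2012), 1--42.

\bibitem[Huy1]{Huy} D. Huybrechts, \emph{On derived categories of K3 surfaces,
symplectic automorphisms and the Conway group}, Adv. Stud. Pure Math. 69 (2016),
387--405.

\bibitem[Huy2]{HuyK3} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge
University Press, 2016.

\bibitem[KR]{KR} M. Krannich and O. Randal-Williams, \emph{Mapping class groups of
simply connected high-dimensional manifolds need not be arithmetic}, C. R. Math.
Acad. Sci. Paris 358 (2020), 469--473.

\bibitem[Ma]{Ma} S. Ma, \emph{Finiteness of 2-reflective lattices of signature
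$(2,n)$}, Amer. J. Math. 139 (2017), 513--524.

\bibitem[Mor]{Mor} D. Morrison, \emph{On K3 surfaces with large Picard number},
Invent. Math. 75 (1984), 105--121.

\bibitem[NW]{NW} W. Nahm and K. Wendland, \emph{A hiker's guide to K3}, Comm.
Math. Phys. 216 (2001), 85--138.

\bibitem[Nik1]{Nik} V. Nikulin, \emph{Integral symmetric bilinear forms and some of
their applications}, Math. USSR Izv. 14 (1980), 103--167.

\bibitem[Nik2]{Nik2} V. Nikulin, \emph{A remark on discriminants for moduli of K3
surfaces as sets of zeros of automorphic forms}, J. Math. Sci. 81 (1996),
2738--2743.

\bibitem[Now]{Now} P. Nowak, \emph{Property $(T)$ and nonlinearity of mapping class
group quotients}, arXiv:2609.12196.

\bibitem[OM]{OM} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer,
1963.

\bibitem[Ouc]{Ouc} G. Ouchi, \emph{Automorphism groups of cubic fourfolds and K3
categories}, Algebr. Geom. 8 (2021), 171--195.

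\bibitem[Plo]{Plo} D. Ploog, \emph{Equivariant autoequivalences for finite group
actions}, Adv. Math. 216 (2007), 62--74.

\bibitem[Pol]{Pol} A. Polishchuk, \emph{Phases of Lagrangian-invariant objects on
abelian varieties}, Kyoto J. Math. 54 (2014), 427--482.

\bibitem[ST]{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived
categories of coherent sheaves}, Duke Math. J. 108 (2001), 37--108.

\bibitem[Sie]{Sie} C. L. Siegel, \emph{\"Uber die analytische Theorie der
quadratischen Formen}, Ann. of Math. (2) 36 (1935), 527--606.

\bibitem[Smi]{Smi} I. Smith, \emph{Stability conditions in symplectic topology},
Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem[Tol]{Tol} D. Toledo, \emph{Projective varieties with non-residually finite
fundamental group}, Publ. Math. Inst. Hautes \'Etudes Sci. 77 (1993), 103--119.
\end{thebibliography}
\end{document}
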